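\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{{p^*}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tu}{\widetilde u}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title[Cutoff for discretized KPZ in weak disorder]{Cutoff for the discretized KPZ equation\\ in the weak disorder regime}
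\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the directed polymer discretization of the Kardar--Parisi--Zhang (KPZ) equation on a torus of side $L$ in dimension $d\ge3$, as a Markov chain on height profiles modulo constants. For every noise strength $\beta$ in the weak disorder phase $(0,\beta_c]$, we prove that the worst-case total variation mixing time is
\[
\frac{d}{2\pi^2}\Big(d-\frac{d+2}{\p(\beta)\wedge2}+o(1)\Big)L^2\log L,
\]
where $\p(\beta)$ is the tail exponent of the polymer partition function. In particular, there is cutoff for all $\beta<\beta_c$. The leading constant does not depend on the noise up to the $L^2$-threshold, and then decreases to zero. At $\beta_c$, the mixing time is much larger than $L^2$ and much smaller than $L^2\log L$. The noise is assumed to have exponential moments and finite Fisher information.
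\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The KPZ equation \cite{KPZ},
\begin{equation}\label{eq:KPZ}
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\dot W,
\end{equation}
describes a randomly growing interface. On a torus, the shape of the interface converges to a stationary law, and one would like to know how long this takes when the torus is large. The sharpest kind of answer is a \emph{cutoff}: the total variation distance to equilibrium stays close to one until a certain time, and then falls to zero within a window of smaller order. After proving cutoff for the Glauber dynamics of the planar Gaussian free field, Ganguly and Gheissari \cite[Section 1.4]{GG} raised the problem of mixing times and cutoff for growth models of KPZ type.

\smallskip We solve this problem in dimensions $d\ge3$, throughout the weak disorder phase, for the following standard discretization of \eqref{eq:KPZ}. Let $L$ be even and $\T\coloneqq(\Z/L\Z)^d$. Given i.i.d.\ random variables $\omega_{t,x}$, put $\lambda(\beta)\coloneqq\log\E[e^{\beta\omega_{1,0}}]$ and
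\begin{equation}\label{eq:growth}
h_t(x)=\log\Big(\frac1{2d}\sum_{y\sim x}e^{h_{t-1}(y)}\Big)+\beta\omega_{t,x}-\lambda(\beta).
\end{equation}
The parameter $\beta>0$ is fixed as $L\to\infty$. No formula for the stationary law is known.

\smallskip For small $\beta$, we find the mixing time suggested by the Edwards--Wilkinson equation, that is, by \eqref{eq:KPZ} without its nonlinear term. For larger $\beta$, still inside the weak disorder phase, this suggestion is wrong. The chain mixes earlier because of rare high peaks of the interface, and the location of the cutoff is given by a tail exponent of the directed polymer model.

\subsection{The directed polymer model}
We make two assumptions on the law of $\omega_{1,0}$ throughout:
\begin{align}
&\E[e^{a|\omega_{1,0}|}]<\infty\quad\text{for all }a>0,\tag{EXP}\label{eq:exp}\\
&\omega_{1,0}\text{ has a density }\varphi\text{ with }\sqrt\varphi\in H^1(\R).\tag{FI}\label{eq:FI}
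\end{align}
The second one says that the Fisher information is finite. Both hold for Gaussian noise.

Let $\eta_{t,x}\coloneqq e^{\beta\omega_{t,x}-\lambda(\beta)}$. In this subsection the environment is indexed by $\N\times\Z^d$. With $\mathbf E$ the expectation for a simple random walk $X$ on $\Z^d$ started at $0$, the point-to-point and point-to-plane partition functions are
\[
\widehat W_n(x)\coloneqq\mathbf E\Big[\prod_{k=1}^n\eta_{k,X_k}\one_{X_n=x}\Big],\qquad W_n\coloneqq\sum_{x\in\Z^d}\widehat W_n(x).
\]
The positive martingale $W_n$ has an almost sure limit $W_\infty$. Define
\[
\p=\p(\beta)\coloneqq\sup\Big\{p\ge1:\sup_n\E[W_n^p]<\infty\Big\},\qquad
\beta_2\coloneqq\sup\Big\{\beta:\sup_n\E[W_n^2]<\infty\Big\}.
\]
The phase diagram is as follows.

\begin{thmx}\label{thmx:phase}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] There is $\beta_c<\infty$ with $0<\beta_2<\beta_c$ such that, almost surely, $W_\infty>0$ if $\beta\le\beta_c$ and $W_\infty=0$ if $\beta>\beta_c$.
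\item[(ii)] We have $1+\frac2d\le\p(\beta)<\infty$ for $\beta\in(0,\beta_c]$. Moreover, $\p(\beta_2)=2$ and $\p(\beta_c)=1+\frac2d$.
\item[(iii)] The function $\p$ is continuous and strictly decreasing on $(0,\beta_c]$.
\end{enumerate}
\end{thmx}

For part (i), see \cite{CY,Com} and, for the behavior at $\beta_c$, \cite{JL1,JL2}. The critical point is finite because $\omega_{1,0}$ has no atoms. Part (ii) is from \cite{JL1,JL2,JLtail} and part (iii) is \cite[Proposition 1.1]{JLnear}. From now on we assume \emph{weak disorder}:
\begin{equation}\tag{WD}\label{eq:WD}
d\ge3\quad\text{and}\quad0<\beta\le\beta_c.
\end{equation}
We need two quantitative results about this phase.

\begin{thmx}\label{thmx:input}
Assume \eqref{eq:WD}.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $\P(\sup_{n,x}\widehat W_n(x)>R)\ge cR^{-\p}$ for all large $R$.
\item[(ii)] For $p\in(1,\p)$ there is $C$ such that $\E[\widehat W_n(x)^p]\le Cn^{-dp/2}e^{-|x|^2/(Cn)}$ for all $n\ge1$ and $x\in\Z^d$. In particular, $\sum_x\E[\widehat W_n(x)^p]\le C'n^{-d(p-1)/2}$.
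\end{enumerate}
\end{thmx}

Both are due to Junk and Lacoin. Part (i) is contained in \cite[Theorem 2.1]{JLtail}. Part (ii) is \cite[Corollary 3]{JLllt}, which extends the local limit theorem of \cite{Jllt} to $\beta_c$.

\subsection{Relation between the polymer model and the periodic KPZ equation}
For $t\in\Z$, let $\T_t$ be the set of $x\in\T$ with $x_1+\dots+x_d\equiv t$ modulo $2$. The recursion \eqref{eq:growth} splits into two independent systems, and we keep the one in which $h_t$ lives on $\T_t$. Put $u_t=e^{h_t}$ on $\T_t$ and $u_t=0$ elsewhere. Then $u$ solves the discrete stochastic heat equation
\begin{equation}\label{eq:SHE}
u_t=\eta_tPu_{t-1},
\end{equation}
where $P$ is the transition matrix of the simple random walk on $\T$ and $\eta_t$ is multiplication by $\eta_{t,\cdot}$. Knowing $h_t$ up to an additive constant is the same as knowing the polymer endpoint distribution $\rho_t\coloneqq u_t/\sum_xu_t(x)$. This is a Markov chain, with $\rho_t$ in the set $\M_t$ of probability vectors on $\T_t$. We allow every $\rho_0\in\M_0$, including point masses.

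The two-step chain is Feller on the compact set $\M_0$, so it has an invariant law $\nu_0$. (Our proof shows that $\nu_0$ is unique for large $L$.) Let $\nu_t$ be the law of $\rho_t$ when $\rho_0\sim\nu_0$; it depends only on the parity of $t$. The distance to equilibrium and the mixing time are
\[
D_L(t)\coloneqq\sup_{\rho_0\in\M_0}\big\|\mathrm{Law}(\rho_t)-\nu_t\big\|_{\mathrm{TV}},\qquad
\tmix^L(\eps)\coloneqq\min\{t:D_L(t)\le\eps\}.
\]
The function $D_L$ is non-increasing. Our result involves the exponent
\begin{equation}\label{eq:kappa}
\kappa=\kappa(\beta)\coloneqq d-\frac{d+2}{\p(\beta)\wedge2}\in\Big[0,\frac{d-2}2\Big].
\end{equation}
It first appeared in the work of Junk \cite{Jfluct}, completed in \cite{JLtail}: on $\Z^d$, an average over the spatial scale $L$ of partition functions of length $L^2$ has fluctuations of size $L^{-\kappa+o(1)}$. Junk and Nakajima \cite{JN} proved the same for their logarithms, when $\p>1+2/d$ and the environment satisfies a concentration inequality. For $\beta<\beta_2$, both fields have Edwards--Wilkinson limits \cite{LZ}.

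\subsection{The main result}

\begin{thm}\label{thm:main}
Assume \eqref{eq:exp}, \eqref{eq:FI} and \eqref{eq:WD}. For every $\eps\in(0,1)$, as $L\to\infty$ along the even integers,
\[
\frac{\tmix^L(\eps)}{L^2\log L}\longrightarrow\frac{d\,\kappa(\beta)}{2\pi^2}
\qquad\text{and}\qquad
\frac{\tmix^L(\eps)}{L^2}\longrightarrow\infty.
\]
\end{thm}

Together with Theorem~\ref{thmx:phase}, this gives three regimes.

\begin{cor}\label{cor:regimes}
Assume $d\ge3$, \eqref{eq:exp} and \eqref{eq:FI}.
\begin{enumerate}
\item[(i)] For $0<\beta\le\beta_2$, there is cutoff at time $\frac{d(d-2)}{4\pi^2}L^2\log L$.
\item[(ii)] For $\beta_2<\beta<\beta_c$, there is cutoff at time $\frac{d\kappa(\beta)}{2\pi^2}L^2\log L$. On this interval the constant decreases strictly and continuously from $\frac{d(d-2)}{4\pi^2}$ to $0$.
\item[(iii)] For $\beta=\beta_c$, we have $L^2\ll\tmix^L(\eps)\ll L^2\log L$.
\end{enumerate}
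\end{cor}

\begin{remark}
Part (iii) shows that the dynamic exponent at the roughening transition, measured by the mixing time, is $z=2$ in all dimensions $d\ge3$. This is the value predicted by Doty and Kosterlitz \cite{DK}. We do not determine the cutoff window, or whether there is cutoff at $\beta_c$, and we make no claim for $\beta>\beta_c$.
\end{remark}

Here is the reason for the constant. The first Fourier coefficient of $\rho_t$ starts at order one and decays at rate $2\pi^2/(dL^2)$. It reveals the initial condition until it reaches the size $L^{-\kappa}$ of its own fluctuations, and this gives the lower bound.

The main work is to show that no other function of the profile remembers the initial condition for longer. One can make two nearby solutions coalesce by modifying the noise that drives one of them. If the modification is spread over all $L^{d+2}$ sites of a diffusive time window, it is undetectable only when the discrepancy is below $L^{-(d-2)/2}$. For $\beta>\beta_2$ this is far smaller than $L^{-\kappa}$. We therefore modify the noise only at rare sites that each carry a fraction roughly $L^{-\kappa}$ of the total mass. These sites are too few to cancel the discrepancy, but they suffice to cancel its averages over macroscopic boxes. Homogenization then reduces the discrepancy by an arbitrarily large factor in time $4L^2$, and we repeat the operation.

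\subsection{Discussion of earlier results on mixing}
On a fixed torus, ergodicity and synchronization for the Burgers and KPZ equations go back to Sinai \cite{Sin91}. Exponential rates were obtained by Rosati \cite{Ros} and, in any dimension for smooth noise, by Gu and Komorowski \cite{GK}; see also the survey \cite{GKsurvey}. The constants in these results depend on $L$ in an unspecified way.

\smallskip In one dimension, sharp results are available for exclusion processes. Schmid and Sly \cite{SS} proved that the totally asymmetric exclusion process on a circle, at a fixed density, mixes in time of order $L^{3/2}$ without cutoff. With open boundaries, there is cutoff in the high and low density phases \cite{ES}. For reversible interfaces, cutoff is known for one-dimensional models with convex potential \cite{CLL} and for the planar free field \cite{GG}; see also \cite{Bri}. We are not aware of an earlier determination of even the order of the mixing time of \eqref{eq:growth} in $d\ge3$, for any $\beta>0$.

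\smallskip Our proof borrows several known ideas. Lower bounds from a slowly decaying Fourier mode are Wilson's method \cite{Wil}. Running two copies with the same noise before trying to merge them is the scheme of \cite{CLL,GG}. Steering one solution towards another by shifting the noise is classical for stochastic PDEs; see for example \cite{Hai}. The role of high peaks beyond $\beta_2$ was discovered in \cite{Jfluct}. For the $L^p$ estimates with $p<2$, we apply Burkholder's inequality one site at a time, as in \cite[Lemma 3.1]{JN}.

\subsection{Further notation}
For vectors indexed by $\T$, we write $\|\cdot\|_p$ for the $\ell^p$ norm and $\langle f,g\rangle=\sum_xf(x)g(x)$. The graph distance on $\T$ is $|x-y|$. Let $\F_t\coloneqq\sigma(\omega_{s,x}:s\le t,\,x\in\T)$ and
\[
A_{s,t}\coloneqq\eta_tP\,\eta_{t-1}P\cdots\eta_{s+1}P,\qquad A_t\coloneqq A_{0,t},\qquad Z_t\coloneqq\|A_t\delta_0\|_1.
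\]
Thus $u_t=A_tu_0$, and $Z_t$ is the partition function on the torus. The transpose of $A_{s,t}$ is $A_{s,t}^*$. We also put
\[
\gamma\coloneqq\frac{2\pi^2}d,\qquad t_L\coloneqq\frac{L^2\log L}\gamma,\qquad
\theta_L\coloneqq1-\frac{1-\cos(2\pi/L)}d,\qquad m\coloneqq\lceil\log L\rceil.
\]
The function $\chi(x)\coloneqq e^{2\pi ix_1/L}$ satisfies $P\chi=\theta_L\chi$, and $\theta_L=1-\gamma L^{-2}+O(L^{-4})$.

The letter $p$ denotes a fixed exponent in $(1,\p\wedge2)$, and $K$ a fixed positive integer. The norm
\[
\tn v\coloneqq L^{d(1-1/p)}\|v\|_p
\]
is comparable to $\|v\|_1$ when $v$ is spread over the torus. Constants $c,C>0$ never depend on $L$, which is taken large in terms of all fixed parameters. Terms $o(1)$ refer to $L\to\infty$. They are uniform in the vectors, sites and times appearing in the statement.

\subsection{Structure of the coupling}
A \emph{control} is a sequence $(\sigma_t)_{1\le t\le T}$ of random vectors such that $\sigma_t$ is $\F_{t-1}$-measurable. Given a nonzero $\tu_0\ge0$ supported on $\T_0$, the \emph{controlled solution} and the \emph{cost} are
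\begin{equation}\label{eq:control}
\tu_t=\eta_t(P\tu_{t-1}+\sigma_t),\qquad
\mathrm{cost}(\sigma)\coloneqq\sum_{t=1}^T\sum_{y\in\T}\Big(\frac{\sigma_t(y)}{P\tu_{t-1}(y)}\Big)^2,
\end{equation}
with $0/0=0$. If the cost is at most $1/4$, then $\tu_t$ stays non-negative and nonzero. Cheap controls hardly change the law of the solution:

\begin{lem}\label{lem:cost}
If $\mathrm{cost}(\sigma)\le b\le1/4$ for every $\omega$, then the laws of $(\tu_t)_{t\le T}$ and $(A_t\tu_0)_{t\le T}$ are within total variation distance $C\sqrt b$. The constant depends only on $\beta$ and $\varphi$.
\end{lem}

We measure the discrepancy between two solutions by $\mathrm{dist}(u',u)\coloneqq\min_{c\in\R}\|u'-cu\|_1$. The next proposition contains the four estimates from which the theorem follows.

\begin{prop}\label{prop:key}
Assume \eqref{eq:exp}, \eqref{eq:FI} and \eqref{eq:WD}.
\begin{enumerate}
\item[(i)] For $\alpha\in\R$, define $\rho^\alpha\in\M_0$ by $\rho^\alpha(x)=2L^{-d}(1+\cos(2\pi x_1/L-\alpha))$ for $x\in\T_0$. Suppose that $t=KL^2$, or that $t=\lfloor at_L\rfloor$ with a fixed $a\in(0,\kappa)$. Then
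\[
\theta_L^{-t}\langle\chi,A_t\rho^\alpha\rangle\longrightarrow\tfrac12e^{i\alpha}\qquad\text{in probability.}
\]
\item[(ii)] Let $a,\eps>0$. For large $L$, all $t\ge at_L$ and all $\rho,\rho'\in\M_0$,
\[
\E[\mathrm{dist}(A_t\rho',A_t\rho)]\le L^{-a+\eps}.
\]
\item[(iii)] Let $\eps,\vartheta\in(0,1)$ and let $L$ be large. Let $\tu_0\ge0$ be nonzero and let $v_0$ be a real vector, both supported on $\T_0$, with $\|v_0\|_1\le L^{-\kappa-2\eps}\|\tu_0\|_1$. There is a control $(\sigma_t)_{t\le4L^2}$, depending measurably on $(\tu_0,v_0)$ and of cost at most $L^{-\eps}$ for every $\omega$, such that the solution of $v_t=\eta_t(Pv_{t-1}+\sigma_t)$ satisfies
\[
\E\|v_{4L^2}\|_1\le\vartheta\|v_0\|_1.
\]
\item[(iv)] There is $B>0$ such that, for every $\eps>0$ and with $n=\lceil\eps\log L\rceil$,
\[
\inf_{\rho\in\M_0}\P\Big(\min_{y\in\T_1}PA_{nL^2}\rho(y)\ge L^{-B}\Big)\longrightarrow1.
\]
\end{enumerate}
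\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:cost} and Proposition~\ref{prop:key}]
\textbf{Lower bound}: Let $t$ be as in part (i) and fix $J\in\N$. For $\alpha\in\{2\pi j/J:0\le j<J\}$, consider the set of $\rho\in\M_t$ for which $\langle\chi,\rho\rangle$ is nonzero and has argument at distance less than $\pi/J$ from $\alpha$ modulo $2\pi$. These $J$ sets are disjoint, so one of them has $\nu_t$-measure at most $1/J$. By part (i), the chain started from the corresponding $\rho^\alpha$ lies in that set at time $t$ with probability $1-o(1)$. Since $J$ is arbitrary, $D_L(t)\to1$. This proves both lower bounds.

\smallskip\textbf{Upper bound}: Fix $\eps\in(0,1)$ and let $\rho,\rho'\in\M_0$. With $B$ from part (iv), put $\vartheta\coloneqq e^{-(B+3)/\eps}$, $n\coloneqq\lceil\eps\log L\rceil$ and
\[
T_0\coloneqq L^2\Big\lceil\frac{(\kappa+5\eps)\log L}\gamma\Big\rceil,\qquad T_j\coloneqq T_0+4jL^2,\qquad T\coloneqq T_n+nL^2+1.
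\]
Let $u_t=A_t\rho$. We construct a controlled solution from $\tu_0=\rho'$ in three phases.

\emph{Phase 1.} No control is used up to time $T_0$. Let $c_0$ be the smallest minimizer in $\mathrm{dist}(\tu_{T_0},u_{T_0})$, and put $v_t\coloneqq\tu_t-c_0u_t$ for $t\ge T_0$. By part (ii), $\E\|v_{T_0}\|_1\le L^{-\kappa-4\eps}$. Whatever control is used later, we have $v_t=\eta_t(Pv_{t-1}+\sigma_t)$.

\emph{Phase 2.} Let $G_{-1}$ be the sure event and
\[
G_j\coloneqq\big\{\|v_{T_i}\|_1\le L^{-\kappa-3\eps}\text{ and }\|\tu_{T_i}\|_1\ge L^{-\eps}\text{ for all }0\le i\le j\big\}.
\]
For $0\le j<n$, we use the control of part (iii) during $(T_j,T_{j+1}]$ if $G_j$ occurs, and no control otherwise. By induction,
\begin{equation}\label{eq:geometric}
\E\big[\|v_{T_j}\|_1\one_{G_{j-1}}\big]\le\vartheta^jL^{-\kappa-4\eps},\qquad0\le j\le n.
\end{equation}
The cost so far is at most $nL^{-\eps}=o(1)$. By Lemma~\ref{lem:cost} and the lower tail bound \eqref{eq:mass} below, $\min_{t\le T_n}\|\tu_t\|_1\ge L^{-\eps}$ with probability $1-o(1)$. Markov's inequality and \eqref{eq:geometric} then give $\P(G_n^c)\le2L^{-\eps}+o(1)$. Also, $\E[\|v_{T_n}\|_1\one_{G_n}]\le L^{-B-3}$.

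\emph{Phase 3.} No control is used during $(T_n,T-1]$, so the conditional expectation of $\|v_t\|_1$ does not increase. By Markov's inequality and part (iv), with probability $1-o(1)$,
\begin{equation}\label{eq:final}
\|v_{T-1}\|_1\le L^{-B-2}\qquad\text{and}\qquad\min_{y\in\T_1}P\tu_{T-1}(y)\ge L^{-B-1}.
\end{equation}
We set $\sigma_T=-Pv_{T-1}$ if \eqref{eq:final} holds, and $\sigma_T=0$ otherwise. This step costs at most $L^{-2}$.

On the event \eqref{eq:final} we get $v_T=0$, and hence $\tu_T/\|\tu_T\|_1=u_T/\|u_T\|_1$. The total cost is at most $nL^{-\eps}+L^{-2}$. By Lemma~\ref{lem:cost}, the laws at time $T$ of the chains started from $\rho$ and $\rho'$ are therefore at total variation distance $o(1)$, uniformly in $\rho,\rho'$. Integrating $\rho$ against $\nu_0$ gives $D_L(T)\to0$. Since $T/t_L\to\kappa+5(1+\gamma)\eps$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

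\subsection{Outline}
Section~\ref{sec:prel} collects standard tools. In Section~\ref{sec:approx} we transfer Theorem~\ref{thmx:input}(ii) to the torus and prove homogenization estimates for signed data. Section~\ref{sec:tails} bounds the solution from below and shows that high points are abundant. It contains the proof of Proposition~\ref{prop:key}(iv). Parts (i) and (ii) are proved in Section~\ref{sec:relax}, and part (iii) in Section~\ref{sec:control}. Lemma~\ref{lem:cost} is proved in the appendix.

\section{Preliminaries}\label{sec:prel}

We start with four elementary properties of the matrices $A_t$. First, $|A_tv|\le A_t|v|$ and $\E[A_t]=P^t$, so
\begin{equation}\label{eq:l1}
\E\|A_tv\|_1\le\|v\|_1.
\end{equation}
Second, for a probability vector $\rho$, the martingale $\|A_t\rho\|_1$ is a convex combination of copies of $Z_t$. Jensen's inequality gives, for $q\ge1$ and for $q<0$,
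\begin{equation}\label{eq:jensen}
\E\|A_t\rho\|_1^q\le\E[Z_t^q]\le\E[Z_{s+t}^q]\le\E[Z_s^q]\,\E[Z_t^q]<\infty.
\end{equation}
Third, reversing the order of $\eta_1,\dots,\eta_t$ preserves the law of the environment and turns $PA_t$ into $A_t^*P$. In particular, $PA_t\one(y)$ has the law of $Z_t$. Fourth, by telescoping,
\begin{equation}\label{eq:duhamel}
\langle f,A_tv\rangle-\langle P^{t-s}f,A_sv\rangle=\sum_{k=s+1}^t\sum_{y\in\T}P^{t-k}f(y)\,PA_{k-1}v(y)\,(\eta_{k,y}-1).
\end{equation}
When the pairs $(k,y)$ are ordered lexicographically, the summands are martingale differences.

\begin{lem}\label{lem:bh}
Let $(D_i)$ and $(D_i')$ be finite martingale difference sequences.
\begin{enumerate}
\item[(i)] We have $\E|\sum_iD_i|^p\le C\sum_i\E|D_i|^p$.
\item[(ii)] If $|D_i|\le|D'_i|$ for all $i$, then $\E|\sum_iD_i|^p\le C\,\E|\sum_iD_i'|^p$.
\end{enumerate}
The constants depend only on $p$.
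\end{lem}

\begin{proof}
By \cite[Theorem 9]{Bur}, $\E|\sum_iD_i|^p$ is bounded above and below by constant multiples of $\E[(\sum_iD_i^2)^{p/2}]$. This gives (ii). It also gives (i), since $x\mapsto x^{p/2}$ is subadditive.
\end{proof}

\begin{lem}\label{lem:hk}
There are $c,C>0$, depending only on $d$, such that for $n,n'\ge L^2/4$, $z-x\in\T_n$ and $z-x'\in\T_{n'}$,
\begin{align}
c\le L^dP^n(x,z)&\le C,\label{eq:hk1}\\
|L^dP^n(x,z)-2|&\le C\theta_L^n,\label{eq:hk2}\\
L^d|P^n(x,z)-P^{n'}(x',z)|&\le C\Big(\frac{|x-x'|}L+\frac{|n-n'|}{L^2}\Big).\label{eq:hk3}
\end{align}
\end{lem}

\begin{proof}
The eigenvalues of $P$ are $\psi(k)=\frac1d\sum_j\cos(2\pi k_j/L)$, for $k\in(-L/2,L/2]^d\cap\Z^d$. Shifting $k$ by $(L/2,\dots,L/2)$ changes the sign of $\psi$. So for $z-x\in\T_n$,
\[
L^dP^n(x,z)=2\sum_{k:\,\psi(k)>0}\psi(k)^ne^{2\pi ik\cdot(z-x)/L}.
\]
We have $c|k|^2\le L^2(1-\psi(k))\le C|k|^2$, so $\psi(k)^{L^2/4}\le e^{-c|k|^2/4}$ in this sum. Moreover, $\psi(k)\le\theta_L$ for $k\ne0$. The three upper bounds follow by summing over $k$. The lower bound holds for $n=L^2/4$ by the local central limit theorem on $\Z^d$ \cite[Chapter 2]{LL}, and extends to larger $n$ by the Markov property.
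\end{proof}

We will also use that $\T$ can be partitioned, by greedy coloring, into at most $Cm^d$ \emph{color classes}, within each of which distinct sites are at distance greater than $2m$.

\section{Approximation results}\label{sec:approx}

\subsection{The partition function on the torus}

\begin{prop}\label{prop:torus}
\begin{enumerate}
\item[(i)] There is $C=C(K,p)$ such that, for $1\le t\le KL^2$ and all $v\in\R^\T$,
\[
\E\|A_tv\|_1^p\le C\|v\|_1^p,\qquad\E\|A_tv\|_p^p\le Ct^{-d(p-1)/2}\|v\|_1^p.
\]
\item[(ii)] We have $\max_{m\le t\le KL^2}\E|Z_t-Z_m|^p=o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a path \emph{confined} on $[a,b]$ if its lift to $\Z^d$ satisfies $|X_k-X_a|_\infty<L/4$ for $a\le k\le b$. By the Azuma--Hoeffding maximal inequality, the random walk fails to be confined with probability at most $Ce^{-cL^2/(b-a)}$. A confined path stays in a box that embeds in $\T$. So the contribution of confined paths to $A_{a,b}\delta_x$ has the same law as on $\Z^d$.

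\smallskip\textbf{Part (i)}: By Minkowski's inequality we may take $v=\delta_0$. Fix $q\in(p,\p\wedge2)$, and let $A^\circ_{a,b}$ be $A_{a,b}$ restricted to confined paths. By the definition of $\p$, Theorem~\ref{thmx:input}(ii) and convexity, every probability vector $\rho$ satisfies
\begin{equation}\label{eq:confined}
\E\|A^\circ_{a,b}\rho\|_1^q\le C_0,\qquad\E\|A^\circ_{a,b}\rho\|_q^q\le C_0(b-a)^{-d(q-1)/2}.
\end{equation}

Suppose first that $t\le\tau L^2$, with $\tau>0$ to be chosen. For $0\le j\le J\coloneqq\lfloor\log_2t\rfloor$, cut $[0,t]$ at the times $\lfloor it2^{-j}\rfloor$. This produces $2^j$ intervals with lengths in $[2^{-j-1}t,2^{-j+1}t]$. Let $\Gamma_j$ be the set of paths confined on each of them, and let $\Gamma_{-1}=\emptyset$. Denote by $w_j$ the contribution of $\Gamma_j\setminus\Gamma_{j-1}$ to $A_t\delta_0$. Since $\Gamma_J$ contains every path, $A_t\delta_0\le\sum_jw_j$.

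Apply the first bound of \eqref{eq:confined} on each interval, or the second one on the last interval. With $C_1$ independent of $\tau$, this gives
\[
\E\|w_j\|_1^q\le C_1^{2^j},\qquad\E\|w_j\|_q^q\le C_1^{2^j}t^{-d(q-1)/2}.
\]
For $j\ge1$, the mean $\E\|w_j\|_1$ is at most the random walk probability of $\Gamma_{j-1}^c$, hence at most $C2^je^{-c2^j/\tau}$. Write $p=sq+(1-s)$ with $s\in(0,1)$, so that $s(q-1)=p-1$. H\"older's inequality yields
\[
\E\|w_j\|_1^p+t^{d(p-1)/2}\,\E\|w_j\|_p^p\le2C_1^{s2^j}\big(\E\|w_j\|_1\big)^{1-s}.
\]
For small $\tau$, the $p$-th roots of the right-hand side have a bounded sum over $j$. The claim follows from Minkowski's inequality.

If $\tau L^2<t\le KL^2$, cut $[0,t]$ into a bounded number of intervals of length at most $\tau L^2$, the last of length $\lfloor\tau L^2\rfloor$. Then apply the case just proved to each interval, conditionally on the past.

\smallskip\textbf{Part (ii)}: By part (i) with a larger exponent, it suffices to prove convergence in $L^1$. Fix $\tau\in(0,1)$ and let $n=\lfloor\tau L^2\rfloor$. Couple the environments on $\T$ and on $\Z^d$ so that they agree on $\{|x|_\infty<L/4\}$. Then $Z_m=W_m$, and
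\[
e_L\coloneqq\E|Z_n-Z_m|\le\E|W_n-W_m|+Ce^{-c/\tau}=o(1)+Ce^{-c/\tau}.
\]
For $j\ge1$, put $u=A_{jn}\delta_0$ and $Z_k^x=\|A_{jn,jn+k}\delta_x\|_1$. Then
\[
Z_{(j+1)n}-Z_{jn}=\sum_xu(x)(Z_n^x-Z_m^x)+\sum_xu(x)(Z_m^x-1).
\]
By independence, the first sum has $L^1$ norm at most $e_L$. Within a color class, the variables $Z_m^x-1$ are independent, centered and bounded in $L^p$, and they are independent of $u$. By Lemma~\ref{lem:bh}(i), the second sum has $L^1$ norm at most $Cm^d(\E\|u\|_p^p)^{1/p}$. This is $o(1)$ by part (i), for $jn\le KL^2$.

Since $|Z_t-Z_m|$ is a submartingale, summing over $j$ gives
\[
\limsup_{L\to\infty}\max_{m\le t\le KL^2}\E|Z_t-Z_m|\le CK\tau^{-1}e^{-c/\tau}.
\]
Now let $\tau\downarrow0$.
\end{proof}

The variable $Z_m$ has the law of $W_m$. So for each $K$, $Z_{KL^2}$ converges in law to $W_\infty$ and $\E[Z_{KL^2}^p]\to\E[W_\infty^p]$. The limit does not depend on $K$. Using \eqref{eq:jensen} with $K$ arbitrarily large, we conclude that for each fixed $a>0$,
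\begin{equation}\label{eq:subpoly}
\max_{t\le at_L}\E[Z_t^p]\le L^{o(1)}.
\end{equation}

\subsection{Removing the bulk of the environment}
In weak disorder, only the environment near a fixed endpoint matters. This principle underlies the local limit theorems of \cite{Sin95,Jllt,JLllt}. We need a version that is uniform over all bounded test functions.

\begin{lem}\label{lem:erase}
For $m<t\le KL^2$, $x\in\T$ and $\|f\|_\infty\le1$,
\begin{align}
\E\big|A_t^*f(x)-A_m^*P^{t-m}f(x)\big|&=o(1),\label{eq:erase1}\\
\E\big|A_tf(x)-A_{t-m-1,t}P^{t-m-1}f(x)\big|&=o(1).\label{eq:erase2}
\end{align}
\end{lem}

\begin{proof}
The difference in \eqref{eq:erase1} is given by \eqref{eq:duhamel} with $s=m$ and $v=\delta_x$. In absolute value, each summand is at most the corresponding summand for $f=\one$. For $f=\one$, the sum has the law of $Z_t-Z_m$. So \eqref{eq:erase1} follows from Lemma~\ref{lem:bh}(ii) and Proposition~\ref{prop:torus}(ii).

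In \eqref{eq:erase2}, factor out $\eta_{t,x}$, which has mean one and is independent of the rest. After reversing $\eta_1,\dots,\eta_{t-1}$, what remains is the difference in \eqref{eq:erase1} for the time $t-1$ and the function $Pf$. (It vanishes if $t-1=m$.)
\end{proof}

\subsection{Homogenization for signed data}
The first estimate compares \eqref{eq:SHE} with the heat equation in a weak sense. It allows source terms that depend on the past, provided that no single source is large.

\begin{lem}\label{lem:weak}
Let $T\le KL^2$, let $(\sigma_t)_{t\le T}$ be a control, and let $\|f\|_\infty\le1$. Then
\[
\E\Big|\sum_{t=1}^T\big\langle f,A_{t,T}\eta_t\sigma_t-P^{T-t}\sigma_t\big\rangle\Big|
\le o(1)\sum_{t=1}^T\E\|\sigma_t\|_1+Cm^{d+1}\Big(\sum_{t=1}^T\E\|\sigma_t\|_p^p\Big)^{1/p}.
\]
\end{lem}

\begin{proof}
The sum equals $\sum_{t,y}\sigma_t(y)(Y_{t,y}-\E Y_{t,y})$, where $Y_{t,y}\coloneqq\eta_{t,y}A^*_{t,T}f(y)$. With $t'=(t+m)\wedge T$, let
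\[
Y'_{t,y}\coloneqq\eta_{t,y}A^*_{t,t'}P^{T-t'}f(y).
\]
The two variables have the same mean, and the pair is independent of $\F_{t-1}$. By \eqref{eq:erase1}, $\E|Y_{t,y}-Y'_{t,y}|=o(1)$. So replacing $Y$ by $Y'$ produces the first error term.

The variable $Y'_{t,y}$ is bounded in $L^p$. It depends only on the $\omega_{s,z}$ with $t\le s\le t+m$ and $|z-y|\le m$. Split the pairs $(t,y)$ into $Cm^{d+1}$ groups, according to $t$ modulo $m+1$ and the color class of $y$, and order each group lexicographically. Within a group, $Y'_{t,y}$ is independent of the $\sigma$-field generated by $\F_{t-1}$ and the earlier variables $Y'$. So the summands are martingale differences, and Lemma~\ref{lem:bh}(i) gives the second error term.
\end{proof}

The second estimate turns weak information into $\ell^1$ information. We use that
\begin{equation}\label{eq:trunc}
\big\|v\one_{|v|>ML^{-d}}\big\|_1\le M^{1-p}\tn v^p\qquad\text{for }M>0.
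\end{equation}

\begin{lem}\label{lem:strong}
For $L^2/2\le t\le KL^2$ and $v\in\R^\T$,
\begin{align}
\E\tn{A_tv}&\le C\|v\|_1,\label{eq:smooth}\\
\E\|A_tv\|_1&\le\|P^{t-m-1}v\|_1+o(1)\tn v.\label{eq:strong}
\end{align}
\end{lem}

\begin{proof}
The first bound follows from Proposition~\ref{prop:torus}(i). For the second, assume that $\tn v=1$ and let $v'=v\one_{|v|\le ML^{-d}}$. Summing \eqref{eq:erase2} over $x$ and using \eqref{eq:l1}, we get
\[
\E\|A_tv'\|_1\le\|P^{t-m-1}v'\|_1+o(1)M.
\]
By \eqref{eq:l1} and \eqref{eq:trunc}, replacing $v'$ by $v$ changes each side by at most $M^{1-p}$. Let $M\to\infty$ slowly.
\end{proof}

\section{Lower tails and high points}\label{sec:tails}

\subsection{A negative moment}
On $\Z^d$, a negative moment was obtained by Junk \cite{Jchar} for environments bounded from below. We use a similar restarting argument. The undershoot is controlled through the replica overlap, in the spirit of \cite{CSY}.

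\begin{prop}\label{prop:neg}
There are $r,C>0$, independent of $K$, such that $\E[Z_{KL^2}^{-r}]\le C$ for all $L\ge L_0(K)$. Consequently, for fixed $a>0$, every probability vector $\rho$ and every $z>0$,
\begin{equation}\label{eq:mass}
\P\Big(\min_{t\le at_L}\|A_t\rho\|_1\le z\Big)\le z^rL^{o(1)}.
\end{equation}
\end{prop}

\begin{proof}
Let $\mu$ be a probability vector, $U=\sum_y\mu(y)\eta_{1,y}$ and $I=\|\mu\|_2^2$. Then $\E[(U-1)^2]=\mathrm{Var}(\eta_{1,0})I$ and $\E[(U-1)^4]\le CI^2$. By Jensen's inequality, $\E[U^{\pm2}]\le C$. The Cauchy--Schwarz inequality gives
\[
\E[U^{-1}]-1=\E[(U-1)^2U^{-1}]\le CI
\]
and also
\[
cI^2\le\E[(\sqrt U-1)^2]\;\E[(U-1)^2(\sqrt U+1)^2]\le2\big(1-\E\sqrt U\big)\,CI.
\]
Hence, with $C_2$ independent of $\mu$,
\begin{equation}\label{eq:U}
\E[U^{-1}]-1\le C_2\big(1-\E\sqrt U\big).
\end{equation}

Since $W_\infty>0$, we can fix $b\in(0,1)$ with $\E[(2-W_\infty/b)_+]<1/4$. Let $n=KL^2$ and $S=\inf\{k:Z_k\le b\}$. Doob's inequality for the submartingale $(2-Z_k/b)_+$, and the convergence in law of $Z_n$, show that $\P(S\le n)\le1/4$ for $L\ge L_0(K)$.

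Given $\F_{k-1}$, the ratio $Z_k/Z_{k-1}$ has the form of $U$. For $k\le S$ we have $Z_{k-1}^{-1}\le b^{-3/2}Z_{k-1}^{1/2}$. So \eqref{eq:U} shows that $Z_{k\wedge S}^{-1}+C_2b^{-3/2}Z_{k\wedge S}^{1/2}$ is a supermartingale. In particular, $\E[Z_{n\wedge S}^{-1}]\le1+C_2b^{-3/2}$. By H\"older's inequality,
\[
\E[Z_S^{-r}\one_{S\le n}]\le(1+C_2b^{-3/2})^r\,4^{r-1}\le\tfrac12
\]
for some small $r>0$ that does not depend on $K$. The strong Markov property at $S$ and \eqref{eq:jensen} now give $\E[Z_n^{-r}]\le b^{-r}+\frac12\E[Z_n^{-r}]$. Since this expectation is finite, it is at most $2b^{-r}$.

As in \eqref{eq:subpoly}, it follows that $\E\|A_t\rho\|_1^{-r}\le L^{o(1)}$ for $t\le at_L$. Doob's inequality for the submartingale $\|A_t\rho\|_1^{-r}$ gives \eqref{eq:mass}.
\end{proof}

\subsection{Pointwise lower bounds (Proof of Proposition~\ref{prop:key}(iv))}

\begin{lem}\label{lem:point}
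Fix $\zeta>0$. For $\rho\in\M_0$, $L^2\le t\le2L^2$ and $y\in\T_t$,
\[
\P\big(A_t\rho(y)<L^{-d-\zeta}\big)=o(1).
\]
\end{lem}

\begin{proof}
Let $s=L^2/2$, which is even, and $u=A_s\rho$. Fix $\eps>0$. By Proposition~\ref{prop:neg}, \eqref{eq:jensen} and \eqref{eq:smooth}, the variables $1/\|u\|_1$ and $\tn u$ are tight, uniformly in $\rho$. So by \eqref{eq:trunc} there are $b,M>0$ such that $w\coloneqq u\one_{u\le ML^{-d}}$ satisfies $\|w\|_1\ge b$ with probability at least $1-\eps$.

Condition on $\F_s$ and suppose that $\|w\|_1\ge b$. By \eqref{eq:erase2},
\[
A_t\rho(y)\ge A_{s,t}w(y)=A_{t-m-1,t}P^{t-s-m-1}w(y)+\mathcal E,
\]
where $\E[|\mathcal E|\mid\F_s]=o(1)ML^{-d}$. By \eqref{eq:hk1}, the first term on the right is at least $cbL^{-d}A_{t-m-1,t}\one(y)$. The variable $A_{t-m-1,t}\one(y)$ has the law of $W_m$ times an independent copy of $\eta_{1,0}$, so it converges in law to a positive limit. Hence the probability in the statement is at most $\eps+o(1)$.
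\end{proof}

This estimate is too weak for a union bound over $y$. To strengthen it, we use that $n$ blocks of length $L^2$ give about $n$ chances for a forward and a backward solution to overlap.

\begin{proof}[Proof of Proposition~\ref{prop:key}(iv)]
Call a nonzero vector $g\ge0$, supported on one parity class, \emph{spread} if $g\ge L^{-d-1}\|g\|_1$ on more than half of that class. Apply Markov's inequality to $\|A_{L^2}\rho\|_1$ and to the number of sites of $\T_0$ at which $A_{L^2}\rho<L^{-d-1/2}$. With Lemma~\ref{lem:point}, this gives
\[
q_L\coloneqq\sup_{\rho\in\M_0}\P(A_{L^2}\rho\text{ is not spread})=o(1).
\]
By translation invariance, the same bound holds for $\rho\in\M_1$.

For $y\in\T_1$ and $1\le j\le n-1$, let
\[
f_j\coloneqq A_{jL^2}\rho,\qquad g_j^y\coloneqq\eta_{jL^2+1}P\,\eta_{jL^2+2}P\cdots\eta_{nL^2}P\delta_y.
\]
Then $PA_{nL^2}\rho(y)=\langle f_j,Pg_j^y\rangle$ for every $j$. The sequence $(g^y_{n-i})_i$ has the law of $(A_{iL^2}\delta_y)_i$.

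By the Markov property, the probability that at least half of the $f_j$ are not spread is at most $2^nq_L^{(n-1)/2}$. Since $n\ge\eps\log L$, this is smaller than any negative power of $L$. The same holds for $(g_j^y)_j$, for each $y$. So with probability $1-o(1)$, every $y\in\T_1$ has an index $j$ for which both $f_j$ and $g_j^y$ are spread. By \eqref{eq:mass} and a union bound over $y$, we may also assume that all $f_j$ and $g_j^y$ have $\ell^1$ norm at least $z\coloneqq L^{-(d+1)/r}$.

Take such a $j$ and fix a unit vector $e$. By the pigeonhole principle, there is $x\in\T_0$ for which both $f_j(x)$ and $g_j^y(x+e)$ are at least $zL^{-d-1}$. Thus $\langle f_j,Pg_j^y\rangle\ge z^2L^{-2d-2}/(2d)$, and we can take $B=2d+3+2(d+1)/r$.
\end{proof}

\subsection{Abundance of high points}
A \emph{box} is a product of $d$ integer intervals in $[0,L-1]$, viewed as a subset of $\T$. The next result supplies the sites at which the control will act. It is the only place where we use that the tail of the partition function is heavy. The construction of peaks by concatenation follows an idea from \cite{Jfluct}.

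\begin{prop}\label{prop:high}
For every $\eps>0$ there are $\zeta>0$ and sequences $H=H_L>0$ and $N=N_L\in\N$ with
\begin{equation}\label{eq:NH}
N\ge L^\zeta,\qquad NH^2\ge L^{-2\kappa-\eps}\qquad\text{for large }L,
\end{equation}
such that the following holds for each fixed $\tau\in(0,1)$. If $\rho\in\M_0$ and $Q$ is a box with all sides at least $\tau L$, then with probability $1-o(1)$,
\[
\#\big\{(t,y):L^2<t\le(1+\tau)L^2,\ y\in Q,\ PA_{t-1}\rho(y)\ge H\big\}\ge N.
\]
\end{prop}

\begin{proof}
\textbf{The case $\p\ge2$}: Here $2\kappa=d-2$. Take $\zeta=\eps/4$, $H=L^{-d-\zeta}/(2d)$ and $N=\lceil L^{d+2-\zeta}\rceil$, where we may assume that $\eps<1$. Then \eqref{eq:NH} holds. The given range contains at least $c\tau^{d+1}L^{d+2}$ pairs with $y\in\T_t$. By Lemma~\ref{lem:point}, applied at a neighbor of $y$, each of them is counted with probability $1-o(1)$. By Markov's inequality, at least half of them are counted with probability $1-o(1)$.

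\smallskip\textbf{The case $\p<2$}: Let $\zeta>0$ be small. By Theorem~\ref{thmx:input}(i), we can fix $R>1$ and then $n_0\in\N$ such that
\[
\P\Big(\max_{n\le n_0}\max_x\widehat W_n(x)\ge R\Big)\ge R^{-\p-\zeta}.
\]
Restart the polymer at the first space-time point where the level $R$ is reached, and repeat. The strong Markov property gives
\[
\P\Big(\max_{n\le jn_0}\max_x\widehat W_n(x)\ge R^j\Big)\ge R^{-j(\p+\zeta)}\qquad\text{for all }j\in\N.
\]
Let $j$ be the largest integer with $R^{j(\p+\zeta)}\le L^{d+2-2\zeta}$, and put
\[
\ell\coloneqq jn_0,\qquad H\coloneqq\frac{R^jL^{-d-\zeta}}{2d},\qquad N\coloneqq\lceil L^\zeta\rceil.
\]
Then $H\ge cL^{-d-\zeta+(d+2-2\zeta)/(\p+\zeta)}$. The exponent tends to $-\kappa$ as $\zeta\downarrow0$, so \eqref{eq:NH} holds for small $\zeta$. Since $\ell$ is of order $\log L$, paths of length $\ell$ do not wrap around the torus. The events
\[
E_{t,x}\coloneqq\Big\{\max_{n\le\ell}\|A_{t,t+n}\delta_x\|_\infty\ge R^j\Big\}
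\]
therefore have a common probability $q\ge L^{-d-2+2\zeta}$.

Let $\mathcal G$ be the set of $(t,x)\in(4\ell\Z)^{1+d}$ such that $L^2\le t\le(1+\tau)L^2-2\ell$ and $x$ lies in $Q$ at distance at least $2\ell$ from its faces. Then $|\mathcal G|\ge c\tau^{d+1}L^{d+2}\ell^{-d-1}$. Call $(t,x)\in\mathcal G$ \emph{charged} if $A_t\rho(x)\ge L^{-d-\zeta}$. By Lemma~\ref{lem:point} and Markov's inequality, at least half of the points of $\mathcal G$ are charged with probability $1-o(1)$.

Go through $\mathcal G$ in lexicographic order. Whether $(t,x)$ is charged is determined by $\F_t$. The event $E_{t,x}$ is independent of the $\sigma$-field generated by $\F_t$ and the events attached to earlier points. So the indicators of $E_{t,x}$ at successive charged points form an initial segment of an i.i.d.\ Bernoulli$(q)$ sequence. Since $q|\mathcal G|\ge L^{2\zeta-o(1)}$, Chebyshev's inequality shows that, with probability $1-o(1)$, $E_{t,x}$ occurs at $N$ or more charged points.

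Each such point yields $n\le\ell$ and $y$ with $|y-x|\le\ell+1$ such that $PA_{t+n}\rho(y)\ge H$. The resulting pairs $(t+n+1,y)$ are distinct and lie in the required range.
\end{proof}

\section{Relaxation without control}\label{sec:relax}

\subsection{The first Fourier mode}

\begin{proof}[Proof of Proposition~\ref{prop:key}(i)]
Every value of $x_1$ occurs equally often in $\T_0$. Hence $\rho^\alpha\in\M_0$ and $\langle\chi,\rho^\alpha\rangle=e^{i\alpha}/2$. We have to show that
\[
\mathcal R_t\coloneqq\langle\chi,A_t\rho^\alpha\rangle-\theta_L^t\langle\chi,\rho^\alpha\rangle
\]
is $o(\theta_L^t)$ in probability. The estimates below are applied to its real and imaginary parts.

If $t=KL^2$, then $\theta_L^t\to e^{-\gamma K}$. Lemma~\ref{lem:weak} with the single source $\sigma_1=P\rho^\alpha\le4L^{-d}$ gives $\E|\mathcal R_t|=o(1)$.

If $t=\lfloor at_L\rfloor$, then $\theta_L^t=L^{-a+o(1)}$. Use \eqref{eq:duhamel} with $s=0$. We have $PA_{k-1}\rho^\alpha(y)\le4L^{-d}PA_{k-1}\one(y)$, and the last factor has the law of $Z_{k-1}$. By Lemma~\ref{lem:bh}(i) and \eqref{eq:subpoly},
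\[
\E|\mathcal R_t|^p\le C\,t\,L^{d-dp}\max_{k\le t}\E[Z_k^p]\le L^{d+2-dp+o(1)}.
\]
Since $a<\kappa$, we can choose $p<\p\wedge2$ with $d-(d+2)/p>a$. The claim follows.
\end{proof}

\subsection{Synchronization}

\begin{proof}[Proof of Proposition~\ref{prop:key}(ii)]
We claim that there is $C_3$, independent of $K$, such that for $L\ge L_0(K)$, all $u\in\M_0$ and all $v$ supported on $\T_0$,
\begin{equation}\label{eq:block}
\E\big[\mathrm{dist}(A_{(K+1)L^2}v,A_{(K+1)L^2}u)\big]\le C_3e^{-\gamma K}\,\mathrm{dist}(v,u).
\end{equation}
Neither side changes when a multiple of $u$ is added to $v$, and both are homogeneous in $v$. So we may assume that $\mathrm{dist}(v,u)=\|v\|_1=1$. Let $v'=A_{L^2}v$, $u'=A_{L^2}u$ and
\[
w\coloneqq v'-\frac{\langle\one,v'\rangle}{\|u'\|_1}\,u'.
\]
The left-hand side of \eqref{eq:block} is at most $\E\|A_{L^2,(K+1)L^2}w\|_1$.

The vector $w$ is supported on $\T_0$ and has sum zero. Since $\|w\|_1\le2\|v'\|_1$, we have $\E\|w\|_1\le2$ and $\E\|w\|_1^p\le C$. By \eqref{eq:smooth} and Proposition~\ref{prop:neg}, the variable
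\[
\tn w\le\tn{v'}+\|v'\|_1\,\tn{u'}/\|u'\|_1
\]
is tight, uniformly in $u$ and $v$. We can therefore choose $M=M(K)$ such that $\E[\|w\|_1\one_{\tn w>M}]\le e^{-\gamma K}$ for large $L$.

Because $w$ has sum zero, \eqref{eq:hk2} gives $\|P^{KL^2-m-1}w\|_1\le Ce^{-\gamma K}\|w\|_1$ for large $L$, with $C$ depending only on $d$. Condition on $\F_{L^2}$. Use \eqref{eq:strong} if $\tn w\le M$, and \eqref{eq:l1} otherwise. This gives
\[
\E\|A_{L^2,(K+1)L^2}w\|_1\le2Ce^{-\gamma K}+o(1)M+e^{-\gamma K},
\]
which proves \eqref{eq:block}.

By \eqref{eq:l1}, $\mathrm{dist}(A_t\rho',A_t\rho)$ is a supermartingale, and its initial value is at most $1$. Also, $\mathrm{dist}$ is unchanged when its second argument is normalized. Iterating \eqref{eq:block}, we obtain
\[
\E[\mathrm{dist}(A_t\rho',A_t\rho)]\le\big(C_3e^{-\gamma K}\big)^{\lfloor t/((K+1)L^2)\rfloor}.
\]
For $t\ge at_L$, this is at most $L^{-a+\eps}$ if first $K$ and then $L$ are taken large.
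\end{proof}

\section{Control at high points}\label{sec:control}

The interval $[0,4L^2]$ is used as follows. The discrepancy $v$ first evolves freely until time $L^2$. Shortly afterwards, we cancel its total mass in each small macroscopic box, using $N$ high points of $\tu$ in that box. At time $3L^2$ it is then small in the weak sense, and at time $4L^2$ it is small in $\ell^1$.

\begin{proof}[Proof of Proposition~\ref{prop:key}(iii)]
By homogeneity, assume that $\|\tu_0\|_1=1$. Put $b\coloneqq\|v_0\|_1\le L^{-\kappa-2\eps}$. Let $H$ and $N$ be given by Proposition~\ref{prop:high}, and let $\tau\in(0,1/3)$ be chosen at the end. Partition $\T$ into boxes with sides between $\tau L$ and $3\tau L$. There are at most $\tau^{-d}$ of them.

\smallskip\textbf{Step 1: The control and its cost.} Set $\sigma_t=0$ for $t\le L^2$, and let $w\coloneqq v_{L^2}=A_{L^2}v_0$. By \eqref{eq:l1} and Proposition~\ref{prop:torus}(i),
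\begin{equation}\label{eq:w}
\E\|w\|_1\le b,\qquad\E\|w\|_1^p\le Cb^p,\qquad\E\|w\|_p^p\le CL^{-d(p-1)}b^p.
\end{equation}
If $\|w\|_1>L^\eps b$, we use no control at all. Otherwise, let $a_Q\coloneqq\sum_{x\in Q}w(x)$ for each box $Q$. Go through the pairs $(t,y)$ with $L^2<t\le(1+\tau)L^2$ and $y\in Q$ in lexicographic order, and set
\[
\sigma_t(y)\coloneqq-a_Q/N
\]
at the first $N$ pairs with $P\tu_{t-1}(y)\ge H$, or at all such pairs if there are fewer than $N$. Set $\sigma_t(y)=0$ everywhere else.

Then $\sigma_t$ is $\F_{t-1}$-measurable and supported on $\T_t$. By \eqref{eq:NH}, for every $\omega$ the cost is either zero or at most
\[
\sum_QN\Big(\frac{a_Q}{NH}\Big)^2\le\frac{(L^\eps b)^2}{NH^2}\le L^{-\eps}.
\]
We also have
\begin{equation}\label{eq:sources}
\sum_t\|\sigma_t\|_1\le\|w\|_1,\qquad\sum_t\|\sigma_t\|_p^p\le N^{1-p}\|w\|_1^p.
\end{equation}

Let $G$ be the event that $\|w\|_1\le L^\eps b$ and that every box has at least $N$ pairs in the above range with $P\tu_{t-1}(y)\ge H$. The second condition depends only on the trajectory of $\tu$. It has probability $1-o(1)$ for the uncontrolled solution by Proposition~\ref{prop:high}, and hence for $\tu$ by Lemma~\ref{lem:cost}. Together with \eqref{eq:w}, this gives $\P(G^c)=o(1)$.

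\smallskip\textbf{Step 2: Reduction to the heat equation.} By linearity,
\[
v_{3L^2}=A_{L^2,3L^2}w+\sum_tA_{t,3L^2}\eta_t\sigma_t.
\]
Each nonzero term evolves for a time between $L^2$ and $2L^2$. So \eqref{eq:smooth}, \eqref{eq:w} and \eqref{eq:sources} give $\E\tn{v_{3L^2}}\le Cb$. Let $k\coloneqq L^2-m-1$. Applying \eqref{eq:strong} conditionally on $\F_{3L^2}$, we obtain
\begin{equation}\label{eq:step2a}
\E\|v_{4L^2}\|_1\le\E\|P^kv_{3L^2}\|_1+o(1)b.
\end{equation}

For $z\in\T$, the function $f_z\coloneqq L^dP^k(z,\cdot)$ is bounded by \eqref{eq:hk1}, and $P^kv(z)=L^{-d}\langle f_z,v\rangle$. We apply Lemma~\ref{lem:weak} to $f_z$ with $T=3L^2$, treating $Pw$ as an additional source at time $L^2+1$. By \eqref{eq:w} and \eqref{eq:sources}, the error in that lemma is at most
\[
o(1)b+Cm^{d+1}\big(L^{-d(p-1)}+N^{1-p}\big)^{1/p}b=o(1)b,
\]
since $N\ge L^\zeta$. Averaging over $z$ gives
\begin{equation}\label{eq:step2b}
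\E\|P^kv_{3L^2}-\bar v\|_1=o(1)b,\qquad\text{where}\quad\bar v\coloneqq P^{k+2L^2}w+\sum_tP^{k+3L^2-t}\sigma_t.
\end{equation}

\smallskip\textbf{Step 3: Cancellation.} The vector $\bar v$ is supported on $\T_k$. For $z\in\T_k$, the contribution of a box $Q$ to $\bar v(z)$ is
\[
\sum_{x\in Q\cap\T_0}w(x)P^{k+2L^2}(x,z)+\sum_t\sum_{y\in Q\cap\T_t}\sigma_t(y)P^{k+3L^2-t}(y,z),
\]
where $L^2<t\le(1+\tau)L^2$. By \eqref{eq:hk3}, any two of the transition probabilities in this expression differ by at most $C\tau L^{-d}$. On $G$, their coefficients add up to $a_Q-a_Q=0$. The absolute values of the coefficients add up to at most $2\sum_{x\in Q}|w(x)|$. Summing over $Q$ and $z$, we find
\[
\|\bar v\|_1\le C_4\tau\|w\|_1\qquad\text{on }G,
\]
with $C_4$ depending only on $d$. On $G^c$, we have $\|\bar v\|_1\le2\|w\|_1$ by \eqref{eq:sources}. H\"older's inequality and \eqref{eq:w} give $\E[\|w\|_1\one_{G^c}]=o(1)b$.

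Combining these bounds with \eqref{eq:step2a} and \eqref{eq:step2b} yields $\E\|v_{4L^2}\|_1\le(C_4\tau+o(1))b$. It remains to choose $\tau$ with $C_4\tau<\vartheta$.
\end{proof}

\appendix
\section{Previsible shifts of the environment}

Lemma~\ref{lem:cost} is an adapted version of the classical Hellinger bound for translates of a product measure; see Shepp \cite{She}. We give the short proof.

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Put
\[
g_{t,y}\coloneqq\frac1\beta\log\Big(1+\frac{\sigma_t(y)}{P\tu_{t-1}(y)}\Big).
\]
Then $\tu$ is the solution of \eqref{eq:SHE} in the environment $\omega'\coloneqq\omega+g$. Since $|\log(1+x)|\le2|x|$ for $|x|\le1/2$, we have $\sum_{t,y}g_{t,y}^2\le b'\coloneqq4b/\beta^2$. It suffices to compare the laws of $\omega$ and $\omega'$ up to time $T$.

Number the pairs $(t,y)$ lexicographically as $1,\dots,n$. Each $g_i$ is a function of $\omega_1,\dots,\omega_{i-1}$. By induction, it is also a function of $\omega'_1,\dots,\omega'_{i-1}$, and we write it in this form. Thus $\omega'$ has density $\prod_i\varphi(x_i-g_i(x_1,\dots,x_{i-1}))$. The Hellinger affinity of the two laws is
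\[
\mathcal A=\int_{\R^n}\prod_{i=1}^n\sqrt{\varphi(x_i)\,\varphi(x_i-g_i(x_1,\dots,x_{i-1}))}\;\mathrm dx.
\]
Let $J\coloneqq\frac12\int|(\sqrt\varphi)'|^2$, which is finite by \eqref{eq:FI}. For $s\in\R$,
\[
\int\sqrt{\varphi(x)\varphi(x-s)}\,\mathrm dx=1-\frac12\int\big(\sqrt{\varphi(x)}-\sqrt{\varphi(x-s)}\big)^2\,\mathrm dx\ge1-Js^2.
\]

We show by induction on $n$ that $\mathcal A\ge1-Jb'$, for every $b'$ and every family of such shifts with $\sum_ig_i^2\le b'$. We may assume that $Jb'<1$. The first shift $g_1$ is deterministic. For each $x_1$, the squares of the remaining shifts add up to at most $b'-g_1^2$. Integrating first over $x_2,\dots,x_n$, we get
\[
\mathcal A\ge(1-Jg_1^2)\big(1-J(b'-g_1^2)\big)\ge1-Jb'.
\]
The total variation distance is at most $\sqrt{2(1-\mathcal A)}\le\sqrt{8Jb}/\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bri} A.~Bristiel. Mixing profile for Glauber dynamics of the discrete Gaussian free field starting from super-harmonic functions. arXiv:2609.27689.

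\bibitem{Bur} D.~L. Burkholder. Martingale transforms. \emph{Ann. Math. Statist.}, 37:1494--1504, 1966.

\bibitem{CLL} P.~Caputo, C.~Labb\'e and H.~Lacoin. Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. arXiv:2007.10108.

\bibitem{Com} F.~Comets. \emph{Directed polymers in random environments}. Lecture Notes in Mathematics 2175. Springer, 2017.

\bibitem{CSY} F.~Comets, T.~Shiga and N.~Yoshida. Directed polymers in a random environment: path localization and strong disorder. \emph{Bernoulli}, 9(4):705--723, 2003.

\bibitem{CY} F.~Comets and N.~Yoshida. Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.}, 34(5):1746--1770, 2006.

\bibitem{DK} C.~A. Doty and J.~M. Kosterlitz. Exact dynamical exponent at the Kardar--Parisi--Zhang roughening transition. \emph{Phys. Rev. Lett.}, 69:1979, 1992.

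\bibitem{ES} D.~Elboim and D.~Schmid. Mixing times and cutoff for the TASEP in the high and low density phase. arXiv:2208.08306.

\bibitem{GG} S.~Ganguly and R.~Gheissari. Cutoff for the Glauber dynamics of the lattice free field. arXiv:2108.07791.

\bibitem{GK} Y.~Gu and T.~Komorowski. KPZ on torus: Gaussian fluctuations. arXiv:2104.13540.

\bibitem{GKsurvey} Y.~Gu and T.~Komorowski. Some recent progress on the periodic KPZ equation. arXiv:2408.14174.

\bibitem{Hai} M.~Hairer. Exponential mixing properties of stochastic PDEs through asymptotic coupling. \emph{Probab. Theory Related Fields}, 124:345--380, 2002.

\bibitem{Jchar} S.~Junk. New characterization of the weak disorder phase of directed polymers in bounded random environments. arXiv:2105.03107.

\bibitem{Jllt} S.~Junk. Local limit theorem for directed polymers beyond the $L^2$-phase. arXiv:2307.05097.

\bibitem{Jfluct} S.~Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. \emph{Ann. Probab.}, 53(2):557--596, 2025.

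\bibitem{JL1} S.~Junk and H.~Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

\bibitem{JL2} S.~Junk and H.~Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.

\bibitem{JLtail} S.~Junk and H.~Lacoin. The tail distribution of the partition function for directed polymers in the weak disorder phase. \emph{Comm. Math. Phys.}, 406(3), 2025.

\bibitem{JLllt} S.~Junk and H.~Lacoin. Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

\bibitem{JLnear} S.~Junk and H.~Lacoin. The near-critical behavior for directed polymers in dimensions $d\ge3$. arXiv:2612.34815.

\bibitem{JN} S.~Junk and S.~Nakajima. Equivalence of fluctuations of discretized SHE and KPZ equations in the subcritical weak disorder regime. arXiv preprint, October 2024.

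\bibitem{KPZ} M.~Kardar, G.~Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.}, 56:889--892, 1986.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem{LZ} D.~Lygkonis and N.~Zygouras. Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 58(1), 2022.

\bibitem{Ros} T.~C. Rosati. Synchronization for KPZ. arXiv:1907.06278.

\bibitem{SS} D.~Schmid and A.~Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896.

\bibitem{She} L.~A. Shepp. Distinguishing a sequence of random variables from a translate of itself. \emph{Ann. Math. Statist.}, 36:1107--1112, 1965.

\bibitem{Sin91} Ya.~G. Sinai. Two results concerning asymptotic behavior of solutions of the Burgers equation with force. \emph{J. Stat. Phys.}, 64:1--12, 1991.

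\bibitem{Sin95} Ya.~G. Sinai. A remark concerning random walks with random potentials. \emph{Fund. Math.}, 147:173--180, 1995.

\bibitem{Wil} D.~B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.}, 14(1):274--325, 2004.

\end{thebibliography}

\end{document}
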